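# Local S-Matrices of the Sine-Gordon Model in the Whole Superrenormalizable Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** The massless sine-Gordon model is constructed on two-dimensional Minkowski space for all $\beta^2<8\pi$ and all values of the coupling constant. We obtain unitary local S-matrices, defined for every real test function, which are causal and Poincaré covariant and have the Epstein–Glaser series as their Taylor series. For Gevrey test functions this series converges on a dense domain to an entire function of the coupling. In the algebraic adiabatic limit the S-matrices generate a Haag–Kastler net which obeys the sine-Gordon equation. Such a construction was previously available in the finite regime $\beta^2<4\pi$. The proof reads the change of normal ordering as a renormalization group flow, estimates this flow at complex lapse, and then returns to real time.

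## 1. Motivations and plan

The local S-matrix $S(g)$ is the scattering operator for an interaction which is switched on by a test function $g$. If these operators are unitary and satisfy Bogoliubov's factorization relation, they determine a net of local algebras without any infrared limit [IS, BF]. Brunetti, Dütsch and Fredenhagen [BDF] developed this scheme for formal power series, including non-polynomial interactions. Whether the series belong to actual operators is a separate question.

For the sine-Gordon model, Bahns and Rejzner [BR] proved convergence when $\beta^2<4\pi$, and Bahns, Fredenhagen and Rejzner [BFR] constructed the corresponding net. In that regime no renormalization is needed. The outlook of [BR] poses the extension to the superrenormalizable range $4\pi\le\beta^2<8\pi$, and to our knowledge this has remained open. In that range the singularities on the light cone are not integrable, and infinitely many thresholds accumulate at $8\pi$. We solve this problem here.

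Our starting point is an idea of [BDF]: causal renormalization and Wilson's flow are two descriptions of the same objects. Adding a smooth function to the propagator only changes the normal ordering. Thus the renormalized time-ordered products, which contain no cutoff, can be viewed at any scale. Moreover, interactions split into pieces of small support, and products of separated pieces factorize. We turn these two facts into an inequality which bounds all orders of perturbation theory in terms of finitely many.

The inequality requires a slightly complex metric, so two further steps are needed. An almost analytic extension of the coupling brings us back to real time. Unitarity then improves exponential bounds to polynomial ones, which gives $S(g)$ for all test functions.

Section 2 states the main theorem and compares it with earlier work. Section 3 constructs the perturbation series. Section 4 contains the central estimate. Sections 5 and 6 carry out the two further steps. Section 7 treats the algebraic adiabatic limit, and Section 8 computes the behaviour under scaling. Two technical lemmas are proved in the appendices.

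## 2. Definitions, initial constructions and outlook

Points of Minkowski space $\mathbb M$ are written $x=(t,y)$, and $|x|$ is the Euclidean norm. The Green's functions of $\Box=\partial_t^2-\partial_y^2$ are $E_R=\frac12\mathbf 1_{t\ge|y|}$ and $E_A=\frac12\mathbf 1_{-t\ge|y|}$, and $E=E_R-E_A$. We put
$$\Delta=\beta^2/4\pi\in(0,2).$$

We use the standard vacuum representation of the free field with period $2\pi/\beta$ (cf. [AMS]). Consider rapidly decreasing continuous functions $h$ on $\mathbb R$ which are smooth on both closed half-lines and real at $0$. With Euler's constant $\gamma_E$, set
$$\langle h,h'\rangle=\lim_{\epsilon\downarrow0}\Big(\int_{|k|>\epsilon}\bar h h'\,\frac{dk}{4\pi|k|}+\frac{h(0)h'(0)}{2\pi}\log(e^{\gamma_E}\epsilon)\Big).$$
The Hilbert space $\mathcal H$ is generated by vectors $e(h)$ with $h(0)\in\beta\mathbb Z$ and
$$\langle e(h),e(h')\rangle=\delta_{h(0),h'(0)}\exp\langle h,h'\rangle .$$
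The vacuum is $\Omega=e(0)$. The functions $\varepsilon_{\tau,y}(k)=e^{i|k|\tau-iky}$ with $\operatorname{Im}\tau>0$ satisfy
$$\langle\varepsilon_{\tau',y'},\varepsilon_{\tau,y}\rangle=-\frac1{4\pi}\log\big((y'-y)^2-(\bar\tau'-\tau)^2\big).\tag{2.1}$$

A *source* is a real test function $f$ with $\int f\in\beta\mathbb Z$. Put $\tilde f=\int f(x)\varepsilon_x\,dx$. The Weyl operators $W(f)=e^{i\varphi(f)}$ and the vertex operators $V_q={:}e^{iq\beta\varphi}{:}$, $q=\pm1$, act by
$$W(f)e(h)=e^{-\frac12\langle\tilde f,\tilde f\rangle-\langle\tilde f,h\rangle}e(h+\tilde f),\qquad V_q(x)e(h)=e^{-q\beta\langle\varepsilon_x,h\rangle}e(h+q\beta\varepsilon_x).$$
The second formula is understood as a boundary value from complex times. With $(f,f')=\int ff'$, one has
$$W(f)W(f')=e^{\frac i2(f,Ef')}W(f+f'),\qquad V_q(x)W(f)=e^{iq\beta Ef(x)}W(f)V_q(x).\tag{2.2}$$
The span $\mathcal D$ of the vectors $W(f)\Omega$ is dense. The group $\mathcal P_+^\uparrow$ acts by a positive energy representation $U$. The antiunitary $Je(h)=e(\bar h)$ satisfies $JV_q(x)J=V_q(-x)$ and $JW(f)J=W(f(-\,\cdot))$.

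A *coupling* $g=(g_+,g_-)$ is a test function on $\hat{\mathbb M}=\mathbb M\times\{\pm1\}$. It is *real* if $g_-=\bar g_+$. We write
$$V(g)=\sum_q\int g_qV_q,\qquad (g^\phi)_q=e^{iq\beta\phi}g_q\quad\text{for }\phi\in C^\infty(\mathbb M,\mathbb R).$$
We say that $g$ is *later* than $g'$ if $\operatorname{supp}g$ does not meet the causal past $J^-(\operatorname{supp}g')$. A test function is *Gevrey of order* $\sigma>1$ if, for some $B,R\ge1$,
$$\sup|\partial^\alpha g|\le B\,R^{|\alpha|}(\alpha!)^\sigma\quad\text{for all }\alpha.\tag{2.3}$$
The terms of the Dyson series are formally
$$S_n(g)=\frac{i^n}{n!}\,T\big(V(g)\cdots V(g)\big).$$
They are renormalized in Section 3.

**Main Theorem.** *Let $0<\beta^2<8\pi$. There is a unique map $g\mapsto S(g)$ from real couplings to unitary operators on $\mathcal H$ with the following properties.*

> **C1. Smoothness.** *For $\psi\in\mathcal D$ the map $g\mapsto S(g)\psi$ is smooth, with Taylor series $\sum_nS_n(g)\psi$ at $0$.*
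>
> **C2. Causality.** *$S(g_1+g_2+g_3)=S(g_1+g_2)S(g_2)^{-1}S(g_2+g_3)$ if $g_1$ is later than $g_3$.*
>
> **C3. Covariance.** *$U(\Lambda)S(g)U(\Lambda)^{-1}=S(g\circ\Lambda^{-1})$ for $\Lambda\in\mathcal P_+^\uparrow$.*
>
> **C4. Field shifts.** *$S(g)W(f)=W(f)S(g^{Ef})$ for every source $f$.*
>
> **C5. Convergence.** *For every $0<\eta<1-\beta^2/8\pi$ there is $\sigma>1$ with the following property. If $g$ and $f$ are Gevrey of order $\sigma$ and $\psi=W(f)\Omega$, then*
> $$\|S_n(g)\psi\|\le C^{n+1}(n!)^{-\eta},\qquad S(g)\psi=\sum_nS_n(g)\psi .$$

No smallness of $g$ is assumed. Earlier work falls into two groups.

* **Lorentzian constructions.** The results of [BR, BFR] have been extended to the stress tensor [FC], to de Sitter space [CFM] and to entropy bounds [DA]. All of these assume $\beta^2<4\pi$. The value $4\pi$ itself is special, since it corresponds to free fermions.
* **Euclidean constructions.** The finite regime goes back to Fröhlich [Fr]. Ultraviolet stability up to $8\pi$ is due to [BGN, NRS]. Finite volume constructions in that range are given in [DH, Pe, BRV], and a systematic order-by-order analysis in [Me]. Infinite volume results include [GM], with a mass term and $\beta^2<6\pi$, and [BW], at $\beta^2=4\pi$. These works do not provide the real-time evolution for a coupling that depends on time.

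Several tools below are borrowed. Continuation in an exponent is analytic renormalization [Sp]. Complex lapse is studied in [KS, BN], and almost analytic extensions in [Dy]. Our decomposition of the propagator adapts those of [HS, Ba]. Gaussian weights for large fields are used as in [DH]. The principle that finitely many orders control the remainder is familiar from constructive field theory [BDH] and from rough paths [Ly].

## 3. Causal perturbation theory at complex lapse

### 3.1 Renormalization

We replace $t$ by $wt$, where
$$w=e^{-i\theta},\qquad 0<\theta\le1,\qquad s=\sin\theta,\qquad a=iw .$$
Then $\operatorname{Re}a=\operatorname{Re}a^{-1}=s$. The Feynman propagator becomes
$$\mathcal C(x)=-\frac1{4\pi}\log(y^2+a^2t^2),\qquad |y^2+a^2t^2|\ge s|x|^2 .$$
It is a fundamental solution of $P=-a^{-1}\partial_t^2-a\partial_y^2$. Below, $C,c,p$ denote positive constants which are independent of $\theta$ and may change from line to line. In this section they may depend on the order $n$.

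A point $x\in\hat{\mathbb M}^n$ consists of positions $x_j$ and charges $q_j$. Put $Q=\sum q_j$ and $\rho_x=\beta\sum q_j\delta_{x_j}$. The time-ordered products are governed by
$$u_n(x)=\prod_{i<j}\big((y_i-y_j)^2+a^2(t_i-t_j)^2\big)^{\Delta q_iq_j}.$$

For $0<\operatorname{Re}\Delta<1/n^2$ this function is locally integrable, by Hölder's inequality. It is symmetric, translation invariant, even, and homogeneous of degree $\Delta(Q^2-n)$. Let $\{I,I'\}$ be a partition of the indices. Wherever $x_i\ne x_j$ for all $i\in I$ and $j\in I'$, we have
$$u_n=(u_I\otimes u_{I'})\,\exp\Big(-4\pi\Delta\sum_{i\in I,\,j\in I'}q_iq_j\,\mathcal C(x_i-x_j)\Big).\tag{3.1}$$
With $\mathcal N=\sum_jt_j\partial_{t_j}$ we also have
$$w\partial_wu_n=\mathcal Nu_n .\tag{3.2}$$
To verify (3.2) in the sense of distributions, add $\epsilon$ to each $(y_i-y_j)^2$ and let $\epsilon\downarrow0$. All these relations persist under analytic continuation in $\Delta$.

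For test functions we use the mixed norm
$$|F|_{\rm mix}=\max_{|\alpha_1|,\dots,|\alpha_n|\le2}\ \sup|\partial_{x_1}^{\alpha_1}\cdots\partial_{x_n}^{\alpha_n}F| .$$
The numbers $\Delta_k=2-1/k$, $k\ge1$, are called *thresholds*.

**Proposition 3.1.** *The distribution $u_n$ continues meromorphically to $\{0<\operatorname{Re}\Delta<2,\ |\operatorname{Im}\Delta|<1/n\}$, and it is holomorphic in $w$ for $\operatorname{Im}w<0$. Its poles lie at thresholds $\Delta_k$ with $2k\le n$. For $F$ supported in a fixed compact set,*
$$|u_n(F)|\le Cs^{-p}|F|_{\rm mix},\tag{3.3}$$
*locally uniformly away from the poles. The pole of $u_{2k}$ at $\Delta_k$ is at most simple and occurs only for $Q=0$. Its residue is $c_kw^{1-2k}$ times the $\delta$-distribution of the total diagonal.*

*Proof.* We use induction, starting from $u_1=1$. The regions in which (3.1) applies cover the complement of the total diagonal. There, (3.1) defines a meromorphic family $u^\circ$. The definitions agree on overlaps, since they do so for small $\Delta$. The mixed norm is compatible with tensor products, and the derivatives of the last factor in (3.1) are bounded by powers of $1/s$. Hence $u^\circ$ satisfies (3.3) on compact sets which avoid the total diagonal.

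For a translation invariant function $G$, write $[u,G]=u(G\,h(x_n))$, where $h$ is a fixed test function of integral one. Then $u_n(F)=[u_n,G]$, where $G$ is the integral of $F$ over all translations, and $|G|_{\rm mix}\le C|F|_{\rm mix}$.

Choose an even, translation invariant cutoff $\chi$ which equals $1$ near the diagonal and has compact support modulo translations. Put $\chi'=\chi-\chi(2\,\cdot)$ and
$$\omega=\Delta(n-Q^2)-2(n-1),\qquad G_j(x)=G(2^{-j}x)-G(0)-2^{-j}x\cdot\nabla G(0).$$
For small $\Delta$, a dyadic decomposition and homogeneity give
$$[u_n,G]=[u^\circ,(1-\chi)G]+\frac{[u^\circ,\chi']}{1-2^\omega}\,G(0)+\sum_{j\ge0}2^{j\omega}[u^\circ,\chi'G_j].\tag{3.4}$$
The linear Taylor term has dropped out by parity.

On compact sets, $|G_j|_{\rm mix}\le C4^{-j}|G|_{\rm mix}$. Also $\operatorname{Re}\omega<2$ throughout our domain. Thus (3.4) provides the continuation and the bound. The denominator vanishes only if $Q=0$ and $\Delta=2-2/n$. The dependence of the residue on $w$ follows from (3.2). ∎

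At a threshold we subtract the pole. Fix $k$, and define $u_n^{\rm ren}$ as a sum over all families of disjoint blocks of indices, each block having $2k$ elements and total charge zero. Each block contributes
$$-c_kw^{1-2k}(\Delta-\Delta_k)^{-1}\delta_{\rm block},$$
and the remaining indices contribute $u$.

**Lemma 3.2.** *The family $u_n^{\rm ren}$ is holomorphic at $\Delta_k$ and satisfies (3.1)–(3.3) near that point.*

*Proof.* Each block factor satisfies (3.2). A neutral block concentrated at one point does not contribute to the last factor of (3.1), so (3.1) holds too. For $n\le2k$, holomorphy follows from Proposition 3.1.

Let $n>2k$ and argue by induction. By (3.1), each polar coefficient $v$ is supported on the total diagonal. Every term of $u_n^{\rm ren}(F(\cdot/\ell))$ scales with a power of $\ell$ whose exponent tends to
$$n(2-\Delta_k)+\Delta_kQ^2\ge n/k>2$$
as $\Delta\to\Delta_k$. Cauchy's formula on a small circle therefore gives $v(F(\cdot/\ell))=o(\ell^2)$ as $\ell\to0$. But a translation invariant distribution on the diagonal is a finite sum of terms which scale as $\ell^{2-j}$ with $j\ge0$. Hence $v=0$. Cauchy's formula also gives (3.3). ∎

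From now on $u_n$ means $u_n^{\rm ren}$ if the given $\Delta$ is a threshold. Fix $0<\gamma<2-\Delta$. For $F$ supported in a fixed compact set and $\ell\le1$, we have
$$|u_n(F(\cdot/\ell))|\le Cs^{-p}\,\ell^{\gamma n+\Delta Q^2}|F|_{\rm mix}.\tag{3.5}$$
This follows from homogeneity, combined at a threshold with Cauchy's formula as above.

### 3.2 The series in real time

If all $t_j<0$, then $\operatorname{Im}(wt_j)>0$, and
$$\Psi_w(x)=e\Big(\beta\sum_jq_j\varepsilon_{wt_j,y_j}\Big)$$
is a smooth vector valued function. By (2.1), its derivatives are locally bounded by powers of $1/s$. For $F$ supported in this region, set
$$\Phi_n^\theta(F)=w^nu_n(F\Psi_w).$$
Equation (3.2), the identity $w\partial_w\Psi_w=\mathcal N\Psi_w$, and an integration by parts give
$$\partial_\theta\Phi_n^\theta(F)=i\Phi_n^\theta(\mathcal NF).\tag{3.6}$$

By (3.3) and (3.6), all $\theta$-derivatives of $\Phi^\theta_n(F)$ are $O(\theta^{-p})$ with one and the same integer $p$. Integrate the derivative of order $p+2$ repeatedly, starting from $\theta=1$. This shows that $\Phi_n^\theta(F)$ and its first derivative are bounded by $C\|F\|_{C^r}$ for some $r$, uniformly in $\theta$. Hence the limit $\Phi_n^0(F)$ exists and is a vector valued distribution.

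Guided by (2.2), we define on $\mathcal D$
$$S_n(g)W(f)\Omega=\frac{i^n}{n!}\,W(f)\,\Phi_n^0\big((g^{Ef})^{\otimes n}\big).\tag{3.7}$$
This is unambiguous because distinct vectors $e(h)$ are linearly independent. If $\operatorname{supp}g$ does not lie in $\{t<0\}$, we translate it there and transform back with $U$. The next proof shows that the choice of translation does not matter.

**Proposition 3.3.** *For real couplings and $\psi,\psi'\in\mathcal D$, the formal series $S=\sum S_n$ satisfies C3, C4 and*
$$\langle S(g)\psi',S(g)\psi\rangle=\langle\psi',\psi\rangle,\tag{3.8}$$
$$\langle S(g_1+g_2)\psi',S(g_1+g_2+g_3)\psi\rangle=\langle S(g_2)\psi',S(g_2+g_3)\psi\rangle\quad\text{if $g_1$ is later than $g_3$},\tag{3.9}$$
$$\langle\psi',S(g)\psi\rangle=\langle J\psi,S(g^J)J\psi'\rangle,\qquad g^J_q(x)=\overline{g_q(-x)}.\tag{3.10}$$

*Proof.* C4 follows from (3.7). For the other relations take $\psi=W(\beta f)\Omega$ and $\psi'=W(\beta f')\Omega$, and keep $f,f'$ fixed while $\beta$ varies. Each relation is linear in matrix elements of the form $\langle S_m(g')\psi',S_n(g)\psi\rangle$.

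At $\theta>0$, such a matrix element is $\bar u_m\otimes u_n$ applied to a test function which is entire in $\Delta$. Indeed, the shifted couplings are $e^{4\pi iq\Delta Ef}g_q$. The kernel $\langle W(\beta f')\Psi_w,W(\beta f)\Psi_w\rangle$ is either zero or the exponential of $\Delta$ times a fixed smooth function. By (2.1), its derivatives are bounded by powers of $1/s$, also for complex $\Delta$.

Equation (3.6), applied in both groups of variables, continues to complex $\Delta$. The argument following (3.6) then shows that the limit $\theta\to0$ exists locally uniformly away from the thresholds. So the real-time matrix elements are holomorphic there.

Now let $\Delta>0$ be small, depending on $m+n$. We have $|y\pm wt|\ge|y\pm t\cos\theta|$, and the same bound holds for the factors coming from (2.1). By Hölder's inequality the integrands are locally bounded in $L^2$, uniformly in $\theta$. The limit is therefore the ordinary, absolutely convergent Dyson integral. For that integral the relations are the usual pointwise identities for time-ordered products of local covariant fields [EG, BFR], and no choice of translation enters. They extend to all non-threshold $\Delta$ by the identity theorem.

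Finally, $\Psi_w$ is unchanged by a neutral block concentrated at one point. Near $\Delta_k$ the subtraction therefore amounts to
$$S^{\rm ren}(g)=\exp\Big(\frac{-ir_kI_k(g)}{\Delta-\Delta_k}\Big)S(g),\qquad I_k(g)=\int(g_+g_-)^k,\qquad ir_k=\frac{(-1)^kc_k}{(k!)^2}.\tag{3.11}$$
The residue of (3.8) at order $2k$ shows that $r_k$ is real. On real couplings, $I_k$ is real and invariant under Poincaré transformations, shifts and $g\mapsto g^J$. It is also additive:
$$I_k(g_1+g_2+g_3)=I_k(g_1+g_2)-I_k(g_2)+I_k(g_2+g_3)$$
if $g_1$ and $g_3$ have disjoint supports. So $S^{\rm ren}$ satisfies all the relations near $\Delta_k$, and at $\Delta_k$ by Lemma 3.2. ∎

## 4. The renormalization group estimate

In this section constants are independent of the scale, and depend on $n$ only if they carry a subscript $n$.

### 4.1 Normal ordering at a scale

The symbol of $P$ is $\lambda(\xi)=a^{-1}\xi_0^2+a\xi_1^2$. It satisfies
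$$|\operatorname{Im}\lambda^{-1}|\le s^{-1}\operatorname{Re}\lambda^{-1},\qquad |\lambda|\ge s|\xi|^2 .$$

**Lemma 4.1.** *There is a real smooth function $m$, depending on $\theta$, with the following properties. It is even in $t$ and in $y$, supported in the unit disc, and has integral one. Put $m_\ell=\ell^{-2}m(\cdot/\ell)$, $M_\ell=\hat m_\ell$ and $R_\ell=\mathcal C*m_\ell$. Then:*

1. *$\mathcal C^\ell=\mathcal C-R_\ell$ is supported in $|x|\le\ell$, and $P\mathcal C^\ell=\delta-m_\ell$.*
2. *$M_\ell$ decreases with $\ell$, and $0\le M_\ell(\xi)\le\min\{1,C_j(1+s\ell|\xi|)^{-j}\}$ for every $j$.*
3. *$R_\ell(x)=R_1(x/\ell)-\frac1{2\pi}\log\ell$. On bounded sets, $|\operatorname{Re}R_1|\le C\log(2/s)$ and $|\partial^\alpha R_1|\le C_\alpha s^{-|\alpha|-1}$ for $\alpha\neq0$.*

The proof is in Appendix A. We regard kernels as bilinear forms on distributions, and set
$$u_n^\ell=u_n\,e^{\frac12R_\ell(\rho_x,\rho_x)} .$$
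This is the time-ordered product, normal ordered with respect to $R_\ell$. It has two exact properties.

First, by (3.1) and Lemma 4.1(1),
$$u_n^\ell=u_I^\ell\otimes u_{I'}^\ell\quad\text{wherever }|x_i-x_j|>\ell\text{ for all }i\in I,\ j\in I'.\tag{4.1}$$
Second, for $L>1$ it obeys the flow relation
$$u_n^{L\ell}=e^{-\frac12\Gamma(\rho_x,\rho_x)}u_n^\ell,\qquad \Gamma=R_\ell-R_{L\ell},\qquad\hat\Gamma=\frac{M_\ell-M_{L\ell}}{\lambda}.\tag{4.2}$$

We now introduce norms which are adapted to both. Let $Y$ be a finite union of closed squares of side $4\ell$ centred in $\ell\mathbb Z^2$. For complex functions $\varphi$ which are smooth near $Y$, put
$$\|\varphi\|_Y^2=\sum_{1\le|\alpha|\le4}\ell^{2|\alpha|-2}\int_Y|\partial^\alpha\varphi|^2 .$$
Let $x\in\hat{\mathbb M}^n$ have all its positions in $Y$. Let $D$ be a differential operator at $x$, of order at most two in each position. Define
$$D[\varphi]=e^{-i\rho_x(\varphi)}De^{i\rho_x(\varphi)},\qquad |D|_\kappa=\sup_\varphi|D[\varphi]|\,e^{-\kappa\|\varphi\|_Y^2}.$$
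Here $D[\varphi]$ is a polynomial of degree at most $2n$ in the first and second derivatives of $\varphi$ at the points $x_j$.

For a distribution $v$ on $\hat{\mathbb M}^n$ we set
$$\|v\|_{Y,\ell,\kappa}=\inf\int|D_x|_\kappa\,d\mu(x).$$
The infimum is over all representations $v(F)=\int(D_xF)(x)\,d\mu(x)$, where $\mu$ is a finite positive measure on such configurations and $D_x$ has bounded measurable coefficients.

This norm is subadditive. It is submultiplicative under tensor products when the sets $Y$ are disjoint. It does not increase when $Y$ and $\ell$ are enlarged.

Call a distribution *neutral* if its integral vanishes. Call a kernel $\Gamma$ *sectorial* on a space of real distributions if $|\operatorname{Im}\Gamma(f,f)|\le s^{-1}\operatorname{Re}\Gamma(f,f)$ on that space.

**Lemma 4.2.** *There is $\kappa_0=cs^{10}\le1$ with the following property. Let $Y$ consist of at most $n$ squares, and let $\Gamma$ be a smooth symmetric kernel near $Y\times Y$. Assume that:*

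1. *$\Gamma$ is sectorial on the span of $\rho_x$ and the real neutral distributions supported in $Y$;*
2. *$Y$ is a disjoint union of at most two closed parts, and $\operatorname{Re}\Gamma(f,f)\le\operatorname{Re}R_\ell(f,f)$ for real neutral $f$ supported in one part.*

*Then for $\kappa\le\kappa_0$,*
$$|D\circ e^{-\frac12\Gamma(\rho_x,\rho_x)}|_{3\kappa}\le e^n|D|_\kappa .$$

The proof is in Appendix B. By Lemma 4.1(2), the kernel in (4.2) satisfies both assumptions for every $L$.

### 4.2 The recursion

Two sites of $\ell\mathbb Z^2$ are *adjacent* if their distance in the maximum norm is at most $4\ell$. For $\mathbf c=(c_1,\dots,c_n)\in(\ell\mathbb Z^2)^n$, let $Y(\mathbf c)$ be the union of the squares $c_i+[-2\ell,2\ell]^2$. Write
$$|g|_\ell=\max_{|\alpha|\le2}\ell^{|\alpha|}\sup|\partial^\alpha g|,$$
and define
$$N_{\ell,\kappa}(\mathbf c)=\sup\|u_n^\ell\cdot(g_1\otimes\dots\otimes g_n)\|_{Y(\mathbf c),\ell,\kappa}.$$
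The supremum is over couplings with $|g_i|_\ell\le1$ and $\operatorname{supp}g_i\subset c_i+[-\ell,\ell]^2$.

By (4.1), $N(\mathbf c)\le\prod_IN(\mathbf c_I)$, where $I$ runs over the connected components of $\mathbf c$. Set
$$b_n(\ell,\kappa)=\frac1{n!}\sum_{\mathbf c\text{ connected},\ 0\in\mathbf c}N_{\ell,\kappa}(\mathbf c),\qquad A_n=\sup_{\ell\le1,\ \kappa\le\kappa_0}\kappa^n\ell^{-\gamma n}b_n(\ell,\kappa),$$
and let $A(z)=\sum_{n\ge1}A_nz^n$.

Let $X$ be a finite set of sites. Summing over the partitions into components and using translation invariance gives
$$\frac1{n!}\sum_{\mathbf c\in X^n}N_{\ell,\kappa}(\mathbf c)\le[z^n]\exp\Big(|X|\sum_kb_k(\ell,\kappa)z^k\Big)\le\Big(\frac{\ell^\gamma}\kappa\Big)^n[z^n]\,e^{|X|A(z)},\tag{4.3}$$
where $[z^n]$ denotes the coefficient of $z^n$.

**Lemma 4.3.** *$A_n\le C_ns^{-p_n}$ for every $n$.*

*Proof.* At most $C_n$ configurations occur in $b_n$, and they lie within distance $C_n\ell$ of the origin. Put $v=u_n^\ell\cdot\bigotimes g_i$. By Lemma 4.1(3), the normal ordering factor is $\ell^{-\Delta Q^2}$ times a function of $x/\ell$ whose mixed norm on the relevant bounded set is at most $C_ns^{-p_n}$. Thus (3.5) gives
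$$|v(F)|\le C_ns^{-p_n}\ell^{\gamma n}\max_{|\alpha_j|\le2}\ \sup\ell^{|\alpha|}|\partial^\alpha F|,$$
where the supremum is taken over $\prod_i(c_i+[-\ell,\ell]^2)$.

By the Hahn–Banach and Riesz theorems, $v$ is a sum of measures composed with the operators $\ell^{|\alpha|}\partial^\alpha$. The total mass of these measures is at most $C_ns^{-p_n}\ell^{\gamma n}$. Sobolev's inequality gives
$$|(\ell^{|\alpha|}\partial^\alpha)[\varphi]|\le C_n(1+\|\varphi\|_Y)^{2n}\le C_n\kappa^{-n}e^{\kappa\|\varphi\|_Y^2}.\qquad∎$$

The lemma gives no control of the constants as $n\to\infty$. The flow supplies it.

**Theorem 4.4.** *There is $z_0=cs^p$ such that $A(z_0)\le1$.*

*Proof.* Let $L\ge3$ be an integer with $L\ell\le1$. Choose a partition of unity $\chi_{c'}=\chi((\cdot-c')/\ell)$, $c'\in\ell\mathbb Z^2$, with $\operatorname{supp}\chi\subset[-1,1]^2$. Then $|\chi_{c'}g|_\ell\le C_0|g|_\ell\le C_0|g|_{L\ell}$.

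Take a configuration $\mathbf c$ at scale $L\ell$ and insert this partition in each variable. Only configurations $\mathbf c'$ with $|c_i'-c_i|_\infty\le(L+1)\ell$ contribute, and for these $Y(\mathbf c')\subset Y(\mathbf c)$. By (4.2) and Lemma 4.2,
$$N_{L\ell,\kappa}(\mathbf c)\le(eC_0)^n\sum_{\mathbf c'}N_{\ell,\kappa/3}(\mathbf c').$$

We sum this over connected $\mathbf c$ containing $0$. The set of sites occupied by $\mathbf c$ is a connected set of at most $n$ sites containing $0$, and there are at most $C_1^n$ such sets. For each of them the $c_i'$ lie in a set of at most $9L^2n$ sites. Each $\mathbf c'$ arises from at most $9^n$ configurations $\mathbf c$. Hence (4.3) gives
$$A_n\le\vartheta^n\,[z^n]\exp\big(9L^2nA(z)\big),\qquad\vartheta=27eC_0C_1L^{-\gamma}.\tag{4.4}$$

Fix $L$ so that $\vartheta\le1/6$, and put $d=1/(9L^2)$. Choose $n_0$ such that $2^{1-n_0}\le d/2$ and $n\vartheta^n\le d/2$ for all $n>n_0$. Neither $L$ nor $n_0$ depends on $\theta$. By Lemma 4.3, there is $z_0=cs^p$ with
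$$\sum_{n\le n_0}A_nz_0^n\le d/2 .$$

Write $A_{<n}(z)=\sum_{k<n}A_kz^k$. We show by induction that $A_{<n}(z_0)\le d$ for all $n$. Let $n>n_0$. On the right side of (4.4), $A_n$ occurs only in the term $n\vartheta^nA_n/d\le A_n/2$. Since $A_n$ is finite, this term can be moved to the left. Therefore
$$A_nz_0^n\le2\vartheta^n\exp\big(nA_{<n}(z_0)/d\big)\le2(e\vartheta)^n\le2^{1-n}.$$
These bounds sum over $n>n_0$ to at most $d/2$, which closes the induction. ∎

### 4.3 From the norms to the Hilbert space

**Lemma 4.5.** *Let $Y\subset\{t<-\ell\}$ consist of at most $n$ squares. Then for $v$ on $\hat{\mathbb M}^n$,*
$$\big\|v\big(e^{-\frac12R_\ell(\rho_x,\rho_x)}\Psi_w\big)\big\|\le e^n\|v\|_{Y,\ell,\kappa_0}.$$

*Proof.* It suffices to treat one operator $D$ at one configuration $x$. Let $\iota(t,y)=(-t,y)$. Put $T(t)=at$ for $t\le0$ and $T(t)=\bar at$ for $t\ge0$, and define
$$\mathcal K(x,x')=-\frac1{4\pi}\log\big((y-y')^2+(T(t)-T(t'))^2\big).$$
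On $Y\cup\iota Y$ define a kernel $\Gamma$ as follows. It equals $R_\ell$ if both points lie in $Y$, it equals $\bar R_\ell$ if both lie in $\iota Y$, and it equals $\mathcal K$ otherwise.

Double the configuration by adding the points $\iota x_j$ with charges $-q_j$. The doubled charge distribution $\rho$ is neutral. By (2.1), the squared norm of $D(e^{-\frac12R_\ell(\rho_x,\rho_x)}\Psi_w)$ equals $\tilde De^{-\frac12\Gamma(\rho,\rho)}$. Here $\tilde D$ is the product of $D$ and its reflected complex conjugate, so
$$\tilde D[\varphi]=D[\varphi]\,\overline{D[\bar\varphi\circ\iota]},\qquad|\tilde D|_{\kappa_0}\le|D|_{\kappa_0}^2 .$$
Lemma 4.2, evaluated at $\varphi=0$, bounds the squared norm by $e^{2n}|D|_{\kappa_0}^2$. Its second assumption is clear. It remains to show that $\Gamma$ is sectorial on real neutral distributions $f=f_-+f_+$, with $f_-$ supported in $Y$ and $f_+$ in $\iota Y$.

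For points on opposite sides of $t=0$, the kernel $\mathcal K$ is annihilated by $P$ in the lower variable and by $\bar P$ in the upper one. Since $m_\ell=\delta-P\mathcal C^\ell$ is real, convolution with $m_\ell$ leaves this part of $\mathcal K$ unchanged. For points on the same side, $\mathcal K$ is $\mathcal C$ or $\bar{\mathcal C}$, and $R_\ell-\mathcal C*m_\ell*m_\ell=m_\ell*\mathcal C^\ell$. With $f'=m_\ell*f$ we obtain
$$\Gamma(f,f)=\mathcal K(f',f')+\int M_\ell(1-M_\ell)\Big(\frac{|\hat f_-|^2}{\lambda}+\frac{|\hat f_+|^2}{\bar\lambda}\Big)\frac{d^2\xi}{(2\pi)^2}.$$
The integral lies in the required sector.

For the first term, note that $\phi=\mathcal Kf'$ solves
$$-\partial_t(\dot T^{-1}\partial_t\phi)-\dot T\partial_y^2\phi=f',$$
with $\phi$ and $\dot T^{-1}\partial_t\phi$ continuous at $t=0$. Since $f'$ is neutral, $\phi=O(|x|^{-1})$ and $\nabla\phi=O(|x|^{-2})$. Integration by parts gives
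$$\overline{\mathcal K(f',f')}=\int\dot T^{-1}|\partial_t\phi|^2+\dot T|\partial_y\phi|^2 .$$
This also lies in the sector, because $\dot T\in\{a,\bar a\}$. ∎

**Proposition 4.6.** *Let $K\subset\{t\le-1\}$ be compact. If $g_1,\dots,g_n$ are supported in $K$ and have $C^2$-norm at most $B\ge1$, then*
$$\frac1{n!}\|\Phi_n^\theta(g_1\otimes\dots\otimes g_n)\|\le\exp\big(C_K(B\theta^{-p})^{2/\gamma}\big).$$

*Proof.* Define $\ell$ by $\ell^\gamma=z_0\kappa_0/(eC_0B)$. After decreasing the constant in $z_0$, we may assume $\ell\le1/5$. Decompose each $g_i$ with the partition of unity at scale $\ell$. This involves a set $X$ of at most $C_K\ell^{-2}$ sites. By Lemma 4.5, (4.3) and Theorem 4.4, the left side is at most
$$z_0^n\,[z^n]e^{|X|A(z)}\le e^{|X|A(z_0)}\le e^{C_K\ell^{-2}}.\qquad∎$$

## 5. Return to real time

The bound just obtained diverges as $\theta\to0$, but only like the exponential of a power of $1/\theta$. Gevrey regularity compensates for this. With $p$ as in Proposition 4.6, choose $\sigma>1$ such that $b=1/(\sigma-1)$ satisfies $\gamma b>2p$. Put
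$$\varrho=\frac{2b}{\gamma b-2p},\qquad\nu=(p+3)\varrho .$$

**Theorem 5.1.** *Let $K$ be compact. Every coupling supported in $K$ which satisfies (2.3), real or not, obeys*
$$\sum_n\|S_n(g)\Omega\|\le\exp\big(C_KB^\varrho R^\nu\big).\tag{5.1}$$

*Proof.* By covariance we may assume $K\subset\{t\le-1\}$. In the coordinate $\log(-t)$ the operator $t\partial_t$ is a partial derivative. Since analytic changes of coordinates preserve Gevrey bounds,
$$\|(t\partial_t)^jg\|_{C^r}\le C_rBR^r(C_2R)^j(j!)^\sigma,$$
where $C_2$ depends only on $K$ and $\sigma$.

Let $\chi$ be smooth and decreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
$$G_\theta=\sum_{j\ge0}\frac{\theta^j}{j!}\,\chi\big(4C_2R\theta j^{\sigma-1}\big)\,(-it\partial_t)^jg,\qquad H_\theta=(\partial_\theta+it\partial_t)G_\theta .$$
The $j$-th term of $G_\theta$ has $C^r$-norm at most $C_rBR^r4^{-j}$. Hence $G_\theta\to g$ in every $C^r$ as $\theta\to0$, and $\|G_\theta\|_{C^2}\le CBR^2$.

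In $H_\theta$ the terms cancel except where the cutoffs vary. The surviving indices satisfy $4C_2R\theta(j+1)^{\sigma-1}\ge\frac12$. Each contributes at most $CBR^3(j+1)^\sigma4^{-j}$ to the $C^2$-norm. Thus
$$\|H_\theta\|_{C^2}\le CBR^3e^{-c(R\theta)^{-b}} .$$

By (3.6) and the uniform bounds which follow it,
$$\Phi_n^0(g^{\otimes n})=\Phi_n^1(G_1^{\otimes n})-n\int_0^1\Phi_n^\theta\big(H_\theta\otimes G_\theta^{\otimes(n-1)}\big)\,d\theta .$$
Apply Proposition 4.6 with $4CBR^3$ in place of $B$. By multilinearity this gains a factor $4^{-n}$, and we find
$$\|S_n(g)\Omega\|\le(n+1)4^{-n}\sup_{0<\theta\le1}\exp\Big(C(BR^3\theta^{-p})^{2/\gamma}-c(R\theta)^{-b}+c\Big).$$
Put $v=(R\theta)^{-1}$. The exponent is $C(BR^{p+3})^{2/\gamma}v^{2p/\gamma}-cv^b+c$. By Young's inequality it is at most $C(BR^{p+3})^\varrho$. Summing over $n$ gives (5.1). ∎

Apply (5.1) to $n^{1/\varrho}g$. Since $S_n$ is homogeneous of degree $n$, this gives
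$$\|S_n(g)\Omega\|\le C^{n+1}(n!)^{-1/\varrho}.$$
If we first take $\gamma$ close to $2-\Delta$ and then $\sigma$ close to $1$, the exponent $1/\varrho$ comes arbitrarily close to $1-\beta^2/8\pi$. If $f$ is Gevrey too, so is $g^{Ef}$. Hence (3.7) yields the estimate in C5.

For Gevrey couplings we now write
$$\Phi(g)=\sum_nS_n(g)\Omega .$$
By absolute convergence, the identities of Proposition 3.3 hold for the summed series. In particular, $\|\Phi(g)\|=1$ for real $g$.

## 6. Enlargement of the space of couplings

The bound (5.1) is exponential in the frequency $R$ of the coupling. Unitarity reduces it to a power.

**Lemma 6.1.** *Let $g,f_1,\dots,f_k$ be real couplings supported in $K$ and satisfying (2.3). Then*
$$\|D^k\Phi(g)[f_1,\dots,f_k]\|\le C_{k,B,K}\,R^{\nu k}.$$

*Proof.* By polarization we may take all $f_i$ equal to $f$. The function $F(z)=\Phi(g+zf)$ is entire. It has norm one for real $z$, and norm at most $e^{CR^\nu}$ for $|z|\le2$.

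Apply the maximum principle to the subharmonic function $\log\|F\|$ in the upper and lower half discs of radius $2$. For $|z|\le1$, the harmonic measure of the circular arc is at most $C|\operatorname{Im}z|$. Therefore
$$\log\|F(z)\|\le CR^\nu|\operatorname{Im}z|\qquad(|z|\le1).$$
So $F$ is bounded on $|z|=R^{-\nu}$ by a constant independent of $R$. Cauchy's estimate gives the claim. ∎

**Proposition 6.2.** *$\Phi$ extends uniquely to a smooth map on all real couplings. Its Taylor series at $0$ is $\sum S_n(g)\Omega$.*

*Proof.* Fix $k$, a compact set $K$, and an integer $r>\nu(k+1)$. Choose a real, compactly supported Gevrey function $\omega_0$ of integral one whose moments of orders $1,\dots,r-1$ vanish. Put $\omega_j=4^j\omega_0(2^j\,\cdot)$.

Let $g$ range over a bounded set of real $C^r$ couplings supported in $K$. By Taylor's formula, both
$$g*\omega_j\qquad\text{and}\qquad2^{jr}(g*\omega_{j+1}-g*\omega_j)$$
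satisfy (2.3) with $R=C2^j$ and with $B$ independent of $j$.

The maps $\Phi_{(j)}(g)=\Phi(g*\omega_j)$ are smooth on the Banach space of these couplings. For $i\le k$, write $D^i\Phi_{(j+1)}-D^i\Phi_{(j)}$ as a telescoping sum, changing first the base point and then the directions one at a time. Each term contains one increment of size $2^{-jr}$ and a derivative of $\Phi$ of order at most $k+1$. By Lemma 6.1,
$$\|D^i\Phi_{(j+1)}(g)-D^i\Phi_{(j)}(g)\|\le C\,2^{-j(r-\nu(k+1))}.$$
Hence $\Phi_{(j)}$ converges to a map of class $C^k$.

If $g$ is Gevrey, the functions $g*\omega_j$ satisfy (2.3) uniformly in $j$ and converge to $g$ in $C^\infty$. By Section 5, the limit is then $\Phi(g)$. Gevrey functions are dense, so the extension does not depend on $k$, $\omega_0$ or $\sigma$. Its Taylor coefficients are $S_n(g)\Omega$ for Gevrey $g$, and hence for all $g$ by continuity. ∎

*Proof of the Main Theorem.* For real $g$ define
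$$S(g)W(f)\Omega=W(f)\Phi(g^{Ef}).$$
The identities of Proposition 3.3 hold for Gevrey couplings and sources. They pass to arbitrary ones by mollification and Proposition 6.2. Indeed, mollification preserves $\int f$, and the relation "later than" survives a small enlargement of compact supports.

By (3.8), $S(g)$ extends to an isometry. By (3.10), its adjoint is $JS(g^J)J$, which is also an isometry. Thus $S(g)$ is unitary, and (3.9) becomes C2. Properties C3 and C4 carry over directly. C1 follows from Proposition 6.2, and C5 from Section 5. Finally, C1 and C5 determine $S$ by density. ∎

## 7. The algebraic adiabatic limit

We first include the field itself. For a pair $F=(g,j)$ of a real coupling and a source, define
$$S(F)=e^{\frac i4(j,(E_R+E_A)j)}\,W(j)\,S\big(g^{E_Rj}\big).$$

**Lemma 7.1.** *These operators satisfy C2 and C3. For every real test function $\phi$,*
$$S(g,j+\Box\phi)=e^{i(j,\phi)+\frac i2(\phi,\Box\phi)}S(g^\phi,j).\tag{7.1}$$

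*Proof.* C3 is immediate. Equation (7.1) follows from $W(j+\Box\phi)=W(j)$ and $E_R\Box\phi=E_A\Box\phi=\phi$.

For C2, let $F_1$ be later than $F_3$, and indicate sums by multiple indices. By (2.2) and C4,
$$S(F_{12})^{-1}S(F_{123})=e^{i(j_{12},E_Aj_3)}\,S(0,j_3)\,S(g')^{-1}S(g''),$$
where
$$g'=g_{12}^{\,E_Rj_{123}-E_Aj_3},\qquad g''=g_{123}^{\,E_Rj_{123}} .$$
We must show that this expression is independent of $F_1$. The phase is, by the support assumption.

The difference $g''-g'$ is supported in $J^-(\operatorname{supp}F_3)$. There $g_1$ and $E_Rj_1$ vanish, so the difference is independent of $F_1$. Removing $F_1$ changes $g'$ only in $J^+(\operatorname{supp}F_1)$, which is disjoint from $J^-(\operatorname{supp}F_3)$. Now apply C2 for couplings. ∎

Fix $\zeta\in\mathbb R$ and a double cone $\mathcal O$. Choose a real coupling $g$ with $g_\pm=\zeta$ near $\overline{\mathcal O}$, and put
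$$S_g(F)=S(g)^{-1}S\big((g,0)+F\big).$$
Let $\mathfrak A_\zeta(\mathcal O)$ be the von Neumann algebra generated by the operators $S_g(F)$ with $\operatorname{supp}F\subset\mathcal O$.

**Theorem 7.2.** *For all $0<\beta^2<8\pi$ and $\zeta\in\mathbb R$, the algebra $\mathfrak A_\zeta(\mathcal O)$ is independent of $g$, up to an isomorphism which preserves the labels $F$. These algebras form an isotonous, local and Poincaré covariant net. For $f,j,\phi$ supported in $\mathcal O$,*
$$S_g(f,j+\Box\phi)=e^{i(j,\phi)+\frac i2(\phi,\Box\phi)}\,S_g\big((g+f)^\phi-g,\ j\big).\tag{7.2}$$

*Proof.* We follow the argument of [IS, BF]; see also [BDF, Section 6]. Any other admissible coupling has the form $g+g'+g''$, where $\operatorname{supp}g'$ avoids $J^-(\overline{\mathcal O})$ and $\operatorname{supp}g''$ avoids $J^+(\overline{\mathcal O})$. Applying C2 twice gives
$$S_{g+g'+g''}(F)=S_{g+g''}(F)=S_g(g'')^{-1}S_g(F)S_g(g'').$$
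This proves independence, and it defines compatible embeddings for $\mathcal O_1\subset\mathcal O_2$.

If $F_1$ and $F_2$ are spacelike separated, each is later than the other. Hence
$$S_g(F_1)S_g(F_2)=S_g(F_1+F_2)=S_g(F_2)S_g(F_1).$$
Covariance follows from C3, and (7.2) follows from (7.1). ∎

Relation (7.2) is the dynamical relation of Buchholz and Fredenhagen [BuF] for the Lagrangian $\frac12(\partial\varphi)^2+2\zeta\cos\beta\varphi$. To first order in $\phi$ it is the equation
$$\Box\varphi+2\beta\zeta\sin\beta\varphi=0$$
for the interacting fields.

## 8. Examples

**The Gell-Mann–Low cocycle.** Dilations act unitarily by
$$U_\ell\, e(h)=\ell^{\,h(0)^2/4\pi}e(h(\ell\,\cdot)),\qquad U_\ell V_q(x)U_\ell^{-1}=\ell^\Delta V_q(\ell x).$$
Put $g_\ell=\ell^{\Delta-2}g(\cdot/\ell)$. Away from the thresholds, the argument of Proposition 3.3 gives $U_\ell S(g)U_\ell^{-1}=S(g_\ell)$.

Near a threshold we have $I_k(g_\ell)=\ell^{2k(\Delta-\Delta_k)}I_k(g)$. By (3.11), at $\Delta=\Delta_k$,
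$$U_\ell S(g)U_\ell^{-1}=e^{2ikr_k\log\ell\;I_k(g)}\,S(g_\ell).$$
Both identities extend from formal series to the unitary operators by Sections 5 and 6.

The cocycle of [BDF] is thus a phase, which does not affect the generated algebras. Consequently $\mathfrak A_\zeta(\mathcal O)\cong\mathfrak A_{\ell^{\Delta-2}\zeta}(\ell\mathcal O)$. This is the algebraic Callan–Symanzik equation, here as a statement about von Neumann algebras.

**The first threshold.** For $\beta^2=4\pi$, the distribution $(y^2+a^2t^2)^{-\Delta}$ has residue $-(\pi/a)\delta$ at $\Delta=1$. Hence $c_1=i\pi$ and $r_1=-\pi$. The scaling anomaly is $\exp\big(-2\pi i\log\ell\int g_+g_-\big)$.

## 9. Conclusions

The sine-Gordon model has unitary, causal local S-matrices and a Haag–Kastler net throughout its superrenormalizable range. The construction rests on three facts:

* Factorization and the flow of normal orderings bound all high orders in terms of finitely many low ones.
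* The constants in this bound grow only polynomially as the metric approaches Lorentzian signature.
* Unitarity converts bounds for complex couplings into continuity for smooth real ones.

We have not constructed a vacuum state for the interacting net, and we do not prove the time-slice property. Convergence of the series is asserted only for Gevrey couplings. For general test functions the series is the Taylor expansion of $S$, and we do not know whether it converges.

## Appendix A. Decomposition of the propagator

We prove Lemma 4.1. For $v\in[-1,1]$ put $\mathcal Q_v(\xi)=|\xi|^2+2v\xi_0\xi_1\cos\theta$. Then
$$\tfrac12s^2|\xi|^2\le\mathcal Q_v\le2|\xi|^2,\qquad|\lambda|^2=\mathcal Q_1\mathcal Q_{-1},\qquad|\lambda|^{-2}=\frac12\int_{-1}^1\mathcal Q_v^{-2}\,dv .$$
Choose a smooth radial function supported in $|x|\le\frac12$ whose Fourier transform $\varpi(|\xi|)$ is nonnegative. Normalize it by $\int_0^\infty r^3\varpi(r)\,dr=1$. Define
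$$M_\ell(\xi)=\frac{|\lambda|^2}2\int_{-1}^1dv\int_\ell^\infty r^3\varpi\big(r\sqrt{\mathcal Q_v}\big)\,dr .$$
This is a weighted average over $v$ of the quantities $\int_{\ell\sqrt{\mathcal Q_v}}^\infty r^3\varpi(r)\,dr$. That proves (2). It also shows that $M_\ell=M_1(\ell\,\cdot)$, that $M_\ell(0)=1$, and that $M_\ell$ is even in each variable.

Next,
$$\frac{1-M_\ell}{\lambda}=\frac{\bar\lambda}2\int_{-1}^1dv\int_0^\ell r^3\varpi\big(r\sqrt{\mathcal Q_v}\big)\,dr .$$
The function $\varpi(r\sqrt{\mathcal Q_v})$ is the Fourier transform of a measure supported in $|x|\le r$, and $\bar\lambda$ is a polynomial. So the right side is the Fourier transform of a distribution $\mathcal C^\ell$ supported in $|x|\le\ell$.

It follows that $m_\ell=\delta-P\mathcal C^\ell$ has the same support property. It is smooth by (2). Convolving with $\mathcal C$ gives $\mathcal C*m_\ell=\mathcal C-\mathcal C^\ell$, which proves (1).

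The scaling relation in (3) follows from that of $\mathcal C$. For $\alpha\ne0$,
$$|\partial^\alpha R_1|\le s^{-1}\int|\xi|^{|\alpha|-2}M_1\,d^2\xi\le C_\alpha s^{-|\alpha|-1}.$$

Finally, the integral of $\lambda^{-1}$ over the unit circle equals $2\pi$. This is elementary for $a>0$, and holds for $\operatorname{Re}a>0$ by analyticity. Since $\operatorname{Re}\lambda^{-1}\ge0$,
$$0\le\operatorname{Re}\big(R_1(0)-R_1(x)\big)\le C\int_0^\infty\frac{\min(1,r^2|x|^2)}{1+sr}\,\frac{dr}r .$$
On bounded sets the right side is at most $C\log(2/s)$. As $R_1(0,2)=\mathcal C(0,2)$ is independent of $\theta$, (3) follows. ∎

## Appendix B. Change of normal ordering

We prove Lemma 4.2. Write $\rho=\rho_x$ and $\mathcal A=\operatorname{Re}\Gamma$. Let $\mathcal V$ be the real span of $\rho$ and of the first and second derivatives of the $\delta_{x_j}$.

*Reduction to finite dimensions.* Choose $e_1,\dots,e_d\in\mathcal V$ which are orthonormal for $\mathcal A$ and span $\mathcal V$ modulo null vectors. Put $\varphi_i(x')=\mathcal A(\delta_{x'},e_i)$, and $\varphi_v=\sum v_i\varphi_i$ for $v\in\mathbb C^d$.

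By sectoriality, null vectors of $\mathcal A$ are null for $\Gamma$. The matrix $G_{ij}=\Gamma(e_i,e_j)$ is the identity plus $i$ times a real symmetric matrix, and $\|G\|\le2/s$. For $f,f'\in\mathcal V$,
$$\Gamma(f,f')=\sum_{i,j}f(\varphi_i)\,G_{ij}\,f'(\varphi_j).$$

*Two bounds.* We claim that
$$\|\varphi_v\|_Y^2\le Cs^{-7}|v|^2,\qquad\sum_i\|\varphi_i\|_Y^2\le Cs^{-9}n .\tag{B.1}$$
For the first bound, let $h=(h_\alpha)$ be a real unit vector in $\bigoplus_{1\le|\alpha|\le4}L^2(Y)$. Put $h^\sharp=\sum_\alpha\ell^{|\alpha|-1}(-\partial)^\alpha h_\alpha$. Its restrictions to the two parts of $Y$ are neutral. By assumption (2), positivity of $\mathcal A$ and Lemma 4.1,
$$\mathcal A(h^\sharp,h^\sharp)\le Cs^{-1}\sup_\xi(1+\ell|\xi|)^6M_\ell(\xi)\le Cs^{-7}.$$
Duality and the Cauchy–Schwarz inequality give the first bound for real $v$. The complex case follows because the $\varphi_i$ are real.

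For the second bound, Bessel's inequality gives
$$\sum_i|\partial^\alpha\varphi_i(x')|^2\le\mathcal A(\partial^\alpha\delta_{x'},\partial^\alpha\delta_{x'}).$$
Hence, using $|Y|\le16n\ell^2$,
$$\sum_i\|\varphi_i\|_Y^2\le C|Y|s^{-1}\int(1+\ell|\xi|)^6M_\ell\,d^2\xi\le Cs^{-9}n .$$

*The Gaussian formula.* Let $D'=D\circ e^{-\frac12\Gamma(\rho_x,\rho_x)}$, and let
$$\mathcal L=\tfrac12\Gamma\Big(\frac{\delta}{\delta\varphi},\frac{\delta}{\delta\varphi}\Big).$$
The functional $e^{i\rho_x(\varphi)}$ is an eigenfunction of $\mathcal L$ with eigenvalue $-\frac12\Gamma(\rho_x,\rho_x)$. Differentiating in $x$ gives
$$D'[\varphi]\,e^{i\rho(\varphi)}=e^{\mathcal L}\big(D[\varphi]\,e^{i\rho(\varphi)}\big).$$

Let $X$ be a standard real Gaussian vector in $\mathbb R^d$, and let $r_i=\mathcal A(\rho,e_i)$, so that $|r|^2=\mathcal A(\rho,\rho)$. The field $\varphi_{G^{1/2}X}$ has covariance $\Gamma$ on $\mathcal V$. Since $D[\varphi]$ is a polynomial in functionals from $\mathcal V$, we obtain
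$$D'[\varphi]=e^{-\frac12\Gamma(\rho,\rho)}\;\mathbb E\,D\big[\varphi+\varphi_{G^{1/2}X}+i\varphi_{Gr}\big].$$
Therefore
$$|D'[\varphi]|\le|D|_\kappa\,e^{3\kappa\|\varphi\|_Y^2}\;e^{-\frac12|r|^2+3\kappa\|\varphi_{Gr}\|_Y^2}\;\mathbb E\,e^{3\kappa\|\varphi_{G^{1/2}X}\|_Y^2}.$$

Take $\kappa\le cs^{10}$ with $c$ small. By (B.1),
$$3\kappa\|\varphi_{Gr}\|_Y^2\le C\kappa s^{-9}|r|^2\le\tfrac12|r|^2,$$
so the middle exponential is at most one.

The exponent in the expectation is a positive quadratic form in $X$. Its norm is at most $C\kappa s^{-8}\le\frac14$, and its trace is at most $C\kappa s^{-10}n\le n/2$. Since $(1-2\mu)^{-1/2}\le e^{2\mu}$ for $0\le\mu\le\frac14$, the expectation is at most $e^n$. ∎
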